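\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thr}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}[1]{\,{}^t\!{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Sturm bounds in large genus]{Sharp Sturm bounds for Siegel modular forms of large genus modulo every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

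\begin{abstract}
The known Sturm bound for Siegel modular forms modulo $p$ grows exponentially with the genus $g$. We prove that a form of level one and weight $k$ is determined modulo any prime by its Fourier coefficients of trace at most $(1+o(1))e^{-7/4}(g/2\pi)^{5/2}k$, where the error term depends on $g$ alone. The constant is sharp for every prime. We also prove that the optimal bound for the diagonal entries has order $g^{3/2}k$. As an application, we show that every Fourier coefficient is an integral linear combination of the coefficients in either range.
\end{abstract}

\maketitle

\section{\bf Introduction and Statement of Main Results}

To prove a congruence between two modular forms, one needs to know how many Fourier coefficients have to be compared. In genus one the answer is Sturm's theorem \cite{St}: a form of weight $k$ on a congruence subgroup of index $i$ vanishes modulo a prime as soon as its coefficients up to $ki/12$ do. In genus two, Poor and Yuen \cite{PY2} obtained a bound for the dyadic trace. Choi, Choie and Kikuta \cite{CCK} obtained the bound $ki/10$ for the diagonal entries when $k$ is even and $p\geq5$, and showed that it is sharp in level one. Kikuta and Takemori \cite{KT} treated the remaining primes and weights. In arbitrary genus $g$ and level one, Richter and Westerholt-Raum \cite{RW} proved that the coefficients with diagonal entries at most $(4/3)^gk/16$ suffice.

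In this paper we find the true growth of the Sturm bound with the genus, uniformly in the prime.

Let $\Gamma_g=Sp_g(\Z)$ be the Siegel modular group of genus $g$, and let $M_k(\Gamma)$ be the space of Siegel modular forms of weight $k\geq1$ on a congruence subgroup $\Gamma\subset\Gamma_g$. We write
$$F(Z)=\sum_{T=(t_{ij})\geq0}a_F(T)q^T,\qquad q^T=e^{2\pi i\tr(TZ)}.$$
Throughout, $\p$ is a prime ideal of a number field contained in $\C$, and $p$ is the rational prime below it. We allow $p=2,3$, and $p$ may divide the level. Put
$$\kappa=e^{-7/4}(2\pi)^{-5/2}=0.001756\ldots.$$

\begin{thr}\label{main1}
There is an absolute constant $C_0$, and for every $\eps>0$ there is a number $g_0$ depending only on $\eps$, with the following property. Let $g\geq g_0$, and let $F\in M_k(\Gamma)$ have $\p$-integral Fourier coefficients. Then each of the following conditions implies that $F\equiv0\pmod\p$.
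\begin{enumerate}
\item $a_F(T)\equiv0\pmod\p$ for every $T$ such that
$$\tr T\leq(1+\eps)\,\kappa\,g^{5/2}\,k\,[\Gamma_g:\Gamma].$$
\item $a_F(T)\equiv0\pmod\p$ for every $T$ such that
$$t_{11},\dots,t_{gg}\leq C_0\,g^{3/2}\,k\,[\Gamma_g:\Gamma].$$
\end{enumerate}
\end{thr}

\begin{rem}
\begin{enumerate}
\item In level one, and for every prime, the constant $\kappa$ in (1) and the exponent $3/2$ in (2) are best possible; see Section \ref{examples}. We do not determine the best constant in (2). Our values of $C_0$ and $g_0$ are very large, so the theorem does not improve the known bounds in small genus.
\item Over $\C$, vanishing theorems go back to Siegel and Eichler. Poor and Yuen \cite{PY1} unified them by means of the convex hull of the Fourier support. Recently Bakker and Grushevsky \cite{BG} showed that the largest possible order of vanishing along the boundary, divided by the weight, has order $g$. These results rest on complex analysis and give no bound modulo a prescribed prime.
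\end{enumerate}
\end{rem}

Since no prime is excluded in Theorem \ref{main1}, it has a consequence over $\Z$. For large $g$ it improves the integrality criterion in \cite[Corollary II]{RW}.

\begin{thr}\label{main2}
Let $g\geq g_0$, and let $\Sigma$ be the set of half-integral $T\geq0$ in either range of Theorem \ref{main1} for $\Gamma=\Gamma_g$. Then for every $T'$, the linear form $F\mapsto a_F(T')$ on $M_k(\Gamma_g)$ is a $\Z$-linear combination of the linear forms $F\mapsto a_F(T)$ with $T\in\Sigma$.
\end{thr}

Both theorems come from an inequality for the mean order of vanishing. For $F\not\equiv0\pmod\p$ and a real symmetric matrix $Y\geq0$, set
$$\supp F=\{T: a_F(T)\not\equiv0\ (\mathrm{mod}\ \p)\},\qquad h_F(Y)=\inf_{T\in\supp F}\tr(TY).$$
Let $\mu$ be the invariant probability measure on $SL_g(\Z)\backslash SL_g(\R)$. If $F$ has level one, then $\supp F$ is stable under $T\mapsto\tp{U}TU$ for $U\in GL_g(\Z)$, and we define
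$$m(F)=\int h_F(x\tp{x})\,d\mu(x).$$
For $g=1$ this is the order of $F$ modulo $\p$, and Sturm's theorem says that $m(F)\leq k/12$.

\begin{thr}\label{mean}
Let $g$ exceed an absolute constant. If $F\in M_k(\Gamma_g)$ has $\p$-integral coefficients and $F\not\equiv0\pmod\p$, then
$$m(F)\leq\Big(1+O\Big(\frac{\log g}{g}\Big)\Big)\,e^{-3/4}\Big(\frac{g}{2\pi}\Big)^{3/2}k,$$
with an absolute implied constant.
\end{thr}

The proof has two parts. Intersection theory in characteristic $p$ bounds the volume lying under the small facets of the convex hull of $\supp F$. A given form need not have any small facets. We therefore replace $F$ by its norm under one Hecke correspondence. This changes $m(F)/k$ very little, and it makes the convex hull so round that most directions meet a small facet. To pass from Theorem \ref{mean} to Theorem \ref{main1}, we construct short bases in random lattices.

\section{\bf Proofs of main theorems}

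\subsection{Preliminaries}
Let $N=g(g+1)/2$, and let $\Lambda$ be the lattice of half-integral symmetric matrices. The \emph{coordinates} of $T$ are the $N$ numbers $t_{ii}$ and $2t_{ij}$ $(i<j)$. Volumes of sets of symmetric matrices are measured in these coordinates. We write $Q[b]=\tp{b}Qb$.

We need two classical constants. As $k\to\infty$ through even integers, $\dim M_k(\Gamma_g)\sim V_gk^N$ (see \cite[\S2]{Ta}). The set $\{T>0:\det T\leq1\}$ has volume $v_g$ modulo $GL_g(\Z)$ (see \cite{Mi}). Here
\begin{align*}
V_g&=2^{(g-1)(g-2)/2}\prod_{j=1}^g\frac{2\,(j-1)!\,\zeta(2j)}{(2\pi)^{2j}},\\
v_g&=\frac{2^{1+g(g-1)/2}}{g+1}\prod_{j=2}^g\pi^{-j/2}\,\Gamma(j/2)\,\zeta(j).
\end{align*}
By Stirling's formula, up to factors $1+O(g^{-1}\log g)$,
\begin{equation}\label{stirling}
V_g^{1/N}\approx2e^{-3/2}(2\pi)^{-2}g,\qquad v_g^{1/N}\approx2e^{-3/4}(g/2\pi)^{1/2}.
\end{equation}

For $Y>0$, the infimum defining $h_F(Y)$ is attained, and only at finitely many $T$. The corresponding terms of $F$ form a nonzero Laurent polynomial over the residue field. Hence, as in \cite{PY1}, for forms of any level,
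\begin{equation}\label{add}
h_{FG}(Y)=h_F(Y)+h_G(Y)\qquad(Y>0).
\end{equation}
We call the convex hull of these finitely many $T$ a \emph{face} of $F$, and a \emph{facet} if its dimension is $N-1$. A face $P$ is \emph{$w$-narrow} if, for some $U\in GL_g(\Z)$, each coordinate varies by at most $w$ on $\tp{U}PU$.

\subsection{The volume under the narrow facets}
The Hodge bundle need not be nef in characteristic $p$. The next lemma controls it uniformly in $p$. The use of a destabilizing subgroup of height one is taken from R\"ossler \cite{Ros} and Yuan \cite{Yu}.

\begin{lem}\label{hodge}
Let $G$ be a semi-abelian scheme of relative dimension $g$ over a smooth projective connected curve $C/\overline{\mathbb F}_p$. Let $E=(\Lie G)^\vee$ and $d=\deg E$. Then $d\geq0$, and every invertible subsheaf of $\Sym^j(\Sym^2E)$ has degree at most $2gjd$.
\end{lem}

\begin{proof}
If the generic fibre is abelian, then $d\geq0$ by \cite[Ch.~V, \S2]{FC}. In general, the maximal torus of the generic fibre extends to a subtorus of $G$ \cite[Ch.~I, 2.9]{FC}. Its Lie algebra has degree zero, and we pass to the quotient.

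Let $G_e$ be the pullback of $G$ by the $e$-th power of the Frobenius $\mathrm{Fr}$ of $C$, and let $E_e=(\Lie G_e)^\vee$. For large $e$, the maximal destabilizing subbundle $\mathfrak h$ of $\Lie G_e$ is strongly semistable \cite[Theorem 2.7]{La}. We claim that its slope is at most $p^ed$. We may assume that this slope is positive. Then the $p$-th power map $\mathrm{Fr}^*\mathfrak h\to\Lie G_e$ is zero, by comparison of slopes. So $\mathfrak h$ is the Lie algebra of a finite flat subgroup of height one. The quotient $G'$ by this subgroup is semi-abelian, and there is an exact sequence (see \cite[\S2]{Yu})
$$0\to\mathfrak h\to\Lie G_e\to\Lie G'\to\mathrm{Fr}^*\mathfrak h\to0.$$
Thus $p^ed-(p-1)\deg\mathfrak h=-\deg\Lie G'\geq0$, which proves the claim.

The annihilator of a line subbundle $\mathcal L\subset E_e$ is a subbundle of $\Lie G_e$ of rank $g-1$ and degree $\deg\mathcal L-p^ed$. Hence $\deg\mathcal L\leq gp^ed$. Let $\gamma$ be the genus of $C$, and let $\mathcal M$ be a line bundle of degree $gp^ed+2\gamma$. By Serre duality, $H^1(E_e^\vee\otimes\mathcal M(-y))=0$ for all $y\in C$. So $E_e^\vee\otimes\mathcal M$ is globally generated, and $E_e$ is a subbundle of a sum of copies of $\mathcal M$. Therefore $\Sym^j(\Sym^2E_e)$ is a subbundle of a sum of copies of $\mathcal M^{2j}$. An invertible subsheaf of $\Sym^j(\Sym^2E)$ thus has degree at most $2j(gd+2\gamma p^{-e})$. Let $e\to\infty$.
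\end{proof}

The next proposition is a global inequality in the spirit of Kouchnirenko's theorem \cite{Ko}. We make no nondegeneracy assumption on $F$. Instead we remove base points by differentiating, an idea familiar from \cite{EKL}.

\begin{prop}\label{volume}
Let $g\geq2$, let $F\in M_k(\Gamma_g)$ be $\p$-integral and nonzero modulo $\p$, and let $w\geq0$ be an integer. Let $\Pi$ be the union of the pyramids $[0,1]\cdot P$ over all $w$-narrow facets $P$ of $F$. Then
$$\vol\big(\Pi/GL_g(\Z)\big)\leq V_g\,(k+4gNw)^N.$$
\end{prop}

\begin{proof}
Put $J=2Nw$ and $k'=k+2gJ$. Take finitely many inequivalent $w$-narrow facets $P_a$, chosen in their classes so that each coordinate varies by at most $w$ on $P_a$. Let $Y_a>0$ be the primitive integral matrix defining $P_a$, and let $\Aut Y_a$ be its stabilizer in $GL_g(\Z)$. Since $-1$ acts trivially, it suffices to prove
\begin{equation}\label{goal}
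\sum_a\frac{2\vol([0,1]\cdot P_a)}{|\Aut Y_a|}\leq V_g\,k'^N.
\end{equation}

\emph{Step 1: the compactification.} On a small rational polyhedral cone with $Y_a$ in its interior, $h_F(Y)$ is the minimum of $\tr(vY)$ over the vertices $v$ of $P_a$. The domains of linearity in this cone meet exactly in the ray through $Y_a$. Choose a smooth projective $GL_g(\Z)$-admissible cone decomposition so fine that these finitely many domains are unions of cones. Then each $Y_a$ spans a ray, and on every maximal cone containing $Y_a$ we have $h_F(Y)=\tr(vY)$ for one vertex $v$ of $P_a$.

Fix $n\geq3$ prime to $p$. Let $X$ be a connected component of the resulting toroidal compactification of level $n$ over $\overline{\mathbb F}_p$. We use the following facts from \cite[Ch.~IV, 5.7 and 6.7; Ch.~V]{FC}.
\begin{itemize}
\item $X$ is smooth and projective, its boundary $D$ has normal crossings, and $Sp_g(\Z/n\Z)$ acts on it.
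\item $X$ carries a semi-abelian scheme, whose Hodge bundle $E$ satisfies $\Omega^1_X(\log D)\cong\Sym^2E$. The reduction of $F$ is an invariant section of $\omega^k$, where $\omega=\det E$.
\item The ray through $Y_a$, at the standard cusp, gives a boundary divisor $D_a$ which is a complete toric variety. The completion of $X$ along $D_a$ is that of the torus embedding with character lattice $\frac1n\Lambda$. On it $\omega$ is trivial, and $F$ is given by its Fourier series.
\end{itemize}
Let $\lambda=c_1(\omega)$ and $d_n=|Sp_g(\Z/n\Z)|$. Intersection numbers are constant in flat families, so
\begin{equation}\label{top}
\lambda^N=\tfrac12\,N!\,d_nV_g.
\end{equation}

\emph{Step 2: a nef divisor.} Let $\mathcal D$ be the sheaf of logarithmic differential operators $\omega^k\to\mathcal O_X$ of order at most $J$, with divided powers. In local coordinates $x_1,\dots,x_N$ with $D=\{x_1\cdots x_r=0\}$, it has the basis
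$$x_1^{\alpha_1}\cdots x_r^{\alpha_r}\,\partial^{[\alpha]}\qquad(|\alpha|\leq J),$$
where $\partial^{[\alpha]}$ is the Hasse derivative. The filtration by order gives a filtration of the vector bundle $\mathcal D^\vee$ with quotients $\omega^k\otimes\Sym^j(\Sym^2E)$ for $0\leq j\leq J$.

Let $\mathcal I\subset\mathcal O_X$ be the image of the map $\delta\mapsto\delta F$ on $\mathcal D$. Let $X'\to X$ be the blow-up of this nonzero ideal, and write $\mathcal I\mathcal O_{X'}=\mathcal O(-\Delta)$. Then $\mathcal O(\Delta)$ is a subbundle of the pullback of $\mathcal D^\vee$. On any smooth projective curve $C$ mapping to $X'$, it therefore maps nontrivially to one of the above quotients. Lemma \ref{hodge} gives $\lambda\cdot C\geq0$ and $\Delta\cdot C\leq k'\lambda\cdot C$. So $\lambda$ and $H=k'\lambda-\Delta$ are nef. Since $\Delta$ is effective,
\begin{equation}\label{nef}
k'^N\lambda^N=H^N+\sum_{i=0}^{N-1}\Delta\cdot(k'\lambda)^iH^{N-1-i}\geq\Delta\cdot H^{N-1}.
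\end{equation}

\emph{Step 3: the ideal along $D_a$.} Consider the chart of a maximal cone containing $Y_a$, and let $v$ be the corresponding vertex of $P_a$. There $q^v$ divides $q^T$ for all $T\in\supp F$. The coordinates of the chart are $x_i=q^{e_i}$ for a basis $(e_i)$ of $\frac1n\Lambda$. For $T=\sum c_ie_i$, the operator $x^\alpha\partial^{[\alpha]}$ multiplies $q^T$ by $\prod_i\binom{c_i}{\alpha_i}$. Hence $\mathcal I\subset(q^v)$.

Let $u_1,\dots,u_N$ be the coordinates of $T-v$, and put
$$\Phi(T)=\prod_{i=1}^N\binom{w+u_i}{w}\binom{w-u_i}{w}.$$
This polynomial has degree $J$ and takes values in $\Z_{(p)}$ on $\frac1n\Lambda$. It is therefore a $\Z_{(p)}$-linear combination of the products $\prod_i\binom{c_i}{\alpha_i}$ with $|\alpha|\leq J$. So $\sum\Phi(T)a_F(T)q^T$ lies in the completion of $\mathcal I$. Now $\Phi(v)=1$, and by narrowness $\Phi$ vanishes at every other point of $P_a\cap\Lambda$. Thus this series is $q^v$ times a function whose restriction to $D_a$ is the nonzero constant $a_F(v)$. We conclude that $\mathcal I=(q^v)$ along $D_a$ in this chart.

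It follows that $X'\to X$ is an isomorphism near $D_a$. The multiplicity of $D_a$ in $\Delta$ is the height of $P_a$ above the origin, measured in the lattice $\frac1n\Lambda$. Moreover, $H|_{D_a}$ is the globally generated toric line bundle with polytope $P_a$. So the contribution of $D_a$ to $\Delta\cdot H^{N-1}$ is
$$N!\,n^N\vol([0,1]\cdot P_a).$$
The stabilizer of $D_a$ in $Sp_g(\Z/n\Z)$ is generated by the translations and $\Aut Y_a$. Hence $D_a$ has $d_n/(n^N|\Aut Y_a|)$ translates, each making the same contribution. Different $a$ give different divisors, and all remaining components of $\Delta$ contribute nonnegatively. Now (\ref{top}) and (\ref{nef}) give (\ref{goal}).
\end{proof}

\subsection{Bases of random lattices}
Through $x\mapsto L_x=x^{-1}\Z^g$, we regard $\mu$ as a measure on the lattices of covolume one in $\R^g$. In the next proposition the matrix $Q$ may depend on the lattice, which is essential for our application. The proof uses the mean value formulas of Siegel and Rogers, together with Gaussian sums in the manner of Banaszczyk \cite{Ba}.

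\begin{prop}\label{basis}
There is an absolute constant $C_1$ with the following property. Fix $0<\eps\leq1$. For all $L$ outside a set whose measure tends to $0$ as $g\to\infty$, and for every real symmetric $Q\geq0$:
\begin{enumerate}
\item $L$ has a basis with $\sum_iQ[b_i]\leq(1+2\eps)\frac{g}{2\pi e}\tr Q$;
\item $L$ has a basis with $Q[b_i]\leq C_1\tr Q$ for all $i$.
\end{enumerate}
\end{prop}

\begin{proof}
We choose the vectors one at a time. Towards the end we choose them very close to the span of their predecessors. Then the first $g-1$ vectors span a dense lattice, and the last vector can be short. Throughout, $g$ is large in terms of $\eps$.

\emph{Step 1: a continuous model.} Put $s=\sqrt{(1+\eps)/(2\pi e)}$, $S=e^{17}$, $i_0=g-\lfloor\sqrt g\rfloor$ and $r_i=g-i+1$. Define
$$(s_i,\beta_i)=\begin{cases}(s,\ s\sqrt{r_i})&\text{if }1\leq i\leq i_0,\\(S,\ e^{-ag/r_i})&\text{if }i_0<i\leq g-1,\end{cases}$$
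where $a$ is determined by $\beta_1\cdots\beta_{g-1}=e^{15g}$. We have $\sum_{i\leq i_0}\log\beta_i=\frac12g\log g+O(g)$ and $\sum_{i>i_0}1/r_i=\frac12\log g+O(1)$. So $a=1+o(1)$, and $\beta_i\leq e^{-\sqrt g/2}$ for $i>i_0$.

Given $b_1,\dots,b_j$, let $M_j$ be the lattice they span and $d_j$ its covolume. Let $\Omega_i=\Omega_i(b_1,\dots,b_{i-1})$ be the set of vectors $y+z$ with
$$y\in\R M_{i-1},\quad|y|\leq s_i\sqrt{i-1},\qquad z\perp M_{i-1},\quad(1-g^{-1})\beta_i\leq|z|\leq\beta_i.$$
Its elements have length at most $S\sqrt g$, and the mean of $b\tp{b}$ over $\Omega_i$ is at most $s_i^2I$. The number $\nu_i=\vol(\Omega_i)/\zeta(r_i)$ does not depend on $b_1,\dots,b_{i-1}$. By Stirling's formula,
$$\nu_i=(1+\eps)^{g/2}e^{o(g)}\quad(i\leq i_0),\qquad\nu_i\geq S^g\quad(i>i_0).$$
Choose $b_i=y_i+z_i$ uniformly in $\Omega_i$ for $i=1,\dots,g-1$ in turn. We write $\Ex$ for expectation in this model. Note that $e^{-1}\leq d_j/(\beta_1\cdots\beta_j)\leq1$.

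\emph{Step 2: Gaussian sums.} Put $\Theta_t(M)=\sum_{y\in M}e^{-\pi|y|^2/t^2}$ and $\Psi_j=\Theta_{1/S}(M_j^*)-1$, where $M_j^*$ is the dual lattice in $\R M_j$. Let $R_i$ be the number of points of $M_{i-1}$ of length at most $2s_i\sqrt g$. We claim that, for some $c=c(\eps)>0$,
\begin{equation}\label{small}
\Ex R_i\leq e^{-3cg}\nu_i\quad(1\leq i\leq g-1),\qquad\Ex\Psi_{g-1}\leq e^{-3cg}.
\end{equation}

By Poisson summation, the Gaussian sum over a coset of a lattice is at most the sum over the lattice. Hence $\Theta_t(M_j)\leq\prod_{i\leq j}\Theta_t(|z_i|\Z)$. For $i\leq i_0$ we have $|z_i|\geq sg^{1/4}/2$. So $\Theta_t(M_j)\leq2$ for $j\leq i_0$ and $t\leq g^{1/8}$. This gives $R_i\leq2e^{4\pi g^{3/4}}$ for $i\leq i_0$, which proves the claim for these $i$.

Poisson summation also gives $\Theta_S(M_j)=S^jd_j^{-1}(1+\Psi_j)$. In particular $\Psi_{i_0}\leq2d_{i_0}S^{-i_0}$. For $j>i_0$ we use
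$$1+\Psi_j=\sum_{\xi\in M_{j-1}^*}e^{-\pi S^2|\xi|^2}\sum_{l\in\Z}e^{-\pi S^2(l-\langle\xi,y_j\rangle)^2/|z_j|^2}.$$
The term $\xi=0$ is at most $1+e^{-g}$. A nonzero $\xi$ has a nonzero integral product with some $b_i$, so $|\xi|\geq1/(S\sqrt g)$. The density of $\langle\xi,y_j\rangle$ is then unimodal with maximum at most $1/(S|\xi|)\leq\sqrt g$. Its density modulo $1$ is thus at most $1+\sqrt g$, and the inner sum has mean at most $g\beta_j$. Therefore $\Ex\Psi_j\leq e^{-g}+g\beta_j\Ex\Psi_{j-1}$. By induction,
$$\Ex\Psi_j\leq2e^{-g}+e^{o(g)}\beta_1\cdots\beta_jS^{-g}\qquad(i_0\leq j\leq g-1).$$
In particular $\Ex\Psi_{g-1}\leq3e^{-g}$. In this range $\beta_1\cdots\beta_j\geq e^{15g}$, so we also get $\Ex\Theta_S(M_j)\leq6S^ge^{-15g}$. For $i>i_0$ we have $R_i\leq e^{4\pi g}\Theta_S(M_{i-1})$, and so $\Ex R_i\leq e^{-g}\nu_i$. This proves (\ref{small}).

\emph{Step 3: comparison with a random lattice.} For $0\leq j\leq g-1$, a \emph{node} of $L$ of depth $j$ is a tuple $b=(b_1,\dots,b_j)$ which is part of a basis of $L$ and has $b_i\in\Omega_i$ for all $i$. Its \emph{weight} is $(\nu_1\cdots\nu_j)^{-1}$.

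A lattice of covolume one having $b$ as part of a basis is given by its projection $\bar L\subset M_j^\perp$, which has covolume $1/d_j$, and by a homomorphism $\bar L\to\R M_j/M_j$. Let $\mu_b$ be the probability measure under which $\bar L$ has the invariant distribution and the homomorphism is uniform. Siegel's unfolding \cite{Si}, applied $j$ times, gives for $\phi\geq0$
\begin{equation}\label{unfold}
\int\sum_{b\text{ of depth }j}\frac{\phi(L,b)}{\nu_1\cdots\nu_j}\,d\mu(L)=\Ex\int\phi(L,b)\,d\mu_b(L).
\end{equation}

For a node $b$ of depth $i-1\leq g-2$, let $\mathcal C(b)$ be the set of $v$ such that $(b,v)$ is a node. Let $f$ be an even function supported on $\Omega_i$ with $|f|\leq1$. We claim that under $\mu_b$,
\begin{equation}\label{var}
\sum_{v\in\mathcal C(b)}f(v)\ \text{ has mean }\ \frac1{\zeta(r_i)}\int f\ \text{ and variance at most }\ 6R_i\nu_i.
\end{equation}
Group the terms according to their projection $z$, a primitive vector of $\bar L$. Each group has at most $R_i$ terms. Given $\bar L$, the sum over a group has mean $\bar f(z)=d_{i-1}^{-1}\int f(y+z)\,dy$, and two groups are independent unless their projections agree up to sign. Siegel's formula now gives the stated mean, and it shows that the conditional variance has mean at most $2R_i\nu_i$. For the conditional mean we use the bound
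$$\operatorname{Var}\sum_{z\text{ primitive}}\bar f(z)\leq\frac{4d_{i-1}}{\zeta(r_i)}\int\bar f^{\,2}.$$
It follows from Rogers's second moment formula \cite{Rog} for $r_i\geq3$, and from \cite[Theorem 1]{KY} for $r_i=2$. The right side is at most $4R_i\nu_i$, since $|\bar f|\leq R_i$. This proves (\ref{var}).

Call a node of depth $i-1\leq g-2$ \emph{regular} if $|\mathcal C(b)|\geq(1-g^{-2})\nu_i$ and the average of $v\tp{v}$ over $\mathcal C(b)$ is at most $(s_i^2+g^{-1})I$. Call a node of depth $g-1$ \emph{regular} if $\Psi_{g-1}\leq\frac12$. Apply (\ref{var}) to $f=1$ and to the entries of $v\tp{v}/(S^2g)$. If none of these sums differs from its mean by more than $g^{-4}\nu_i$, then $b$ is regular. So by Chebyshev's inequality, (\ref{small}) and (\ref{unfold}), the total weight of the irregular nodes of $L$ has mean at most $e^{-2cg}$. Outside a set of measure $e^{-cg}$, this total weight is at most $e^{-cg}$. Fix such an $L$.

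\emph{Step 4: choosing the basis.} Start at the empty node. At a regular node $b$ of depth less than $g-1$, append a uniformly random element of $\mathcal C(b)$. At an irregular node, stop. Each node is reached with probability at most twice its weight, so we stop with probability at most $2e^{-cg}$.

At a regular node of depth $g-1$, take a coset $z+y_0+M_{g-1}$ of vectors completing the basis, where $y_0\in\R M_{g-1}$ and $z\perp M_{g-1}$. Then $|z|=1/d_{g-1}\leq1$. Put $b_g=z+y$, where $y\in y_0+M_{g-1}$ is chosen with probability proportional to $e^{-\pi|y|^2/S^2}$. Since $\Psi_{g-1}\leq\frac12$, the sums $\Theta_S$ over any two cosets of $M_{g-1}$ in its span have ratio at most $3$. Completing the square, we see that $\cosh(2\pi\langle u,y\rangle/S)$ has mean at most $3e^\pi$ for each unit vector $u$. So $\langle u,y\rangle^2$ has mean at most $4S^2$, and $b_g\tp{b_g}$ has mean at most $10S^2I$.

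Now let $Q\geq0$. Given the earlier choices, $Q[b_i]$ has mean at most $(s^2+g^{-1})\tr Q$ for $i\leq i_0$, and at most $10S^2\tr Q$ for every $i$. Conditionally on not stopping, $\sum Q[b_i]$ therefore has mean at most $(1+o(1))s^2g\tr Q$. This proves (1).

For (2), run the construction with $\eps=1$, so that $c$ is absolute. Choose $C_1$ with $1-10S^2/C_1>e^{-c}$. By Markov's inequality at each step, the probability that no chosen vector has $Q[b_i]>C_1\tr Q$ is at least $(1-10S^2/C_1)^g$. For large $g$ this exceeds the probability of stopping, which proves (2).
\end{proof}

\subsection{The norm under a Hecke correspondence}
We recall a bound for matrix coefficients.

\begin{lem}[Theorem 1.1 in \cite{Oh}]\label{oh}
Let $g\geq3$, and let $K$ be $\R$ or $\Q_\ell$. Let $\pi$ be a unitary representation of $SL_g(K)$ without nonzero invariant vectors, and let $f,f'$ be unit vectors fixed by the standard maximal compact subgroup. If $a=\diag(a_1,\dots,a_g)$ with $|a_1|\geq\dots\geq|a_g|$, then
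$$|\langle\pi(a)f,f'\rangle|\leq\prod_{i\leq g/2}\Xi_K(|a_i/a_{g+1-i}|),$$
where $\Xi_K$ is the Harish-Chandra function of $PGL_2(K)$.
\end{lem}

We need only that $\Xi_K(1)=1$, $\Xi_\R(4)<1$ and $\Xi_{\Q_\ell}(\ell^2)\leq3/\ell$. In the next lemma we view $h_F$ as the function $x\mapsto h_F(x\tp{x})$, and norms are taken in $L^2(\mu)$.

\begin{lem}\label{smooth}
Let $g$ exceed an absolute constant, let $F$ be as in Theorem \ref{mean}, and let $\ell\neq p$ be a prime. After enlarging the number field, there is a $\p$-integral form $\tilde F\in M_{\tilde k}(\Gamma_g)$, nonzero modulo $\p$, such that $m(\tilde F)<\infty$ and
$$\frac{m(F)}{k}\leq\ell^{2/g}\,\frac{m(\tilde F)}{\tilde k},\qquad\|h_{\tilde F}-m(\tilde F)\|\leq9\ell^{-1/2}m(\tilde F).$$
\end{lem}

\begin{proof}
Write $h=h_F$ and $m=m(F)$. By reduction theory, $h(x)\ll_F\lambda_1(L_x)^{-2}$, where $\lambda_1$ is the length of a shortest nonzero vector. By Siegel's formula, $\mu(\lambda_1<t)\ll_gt^g$. So $h\in L^2(\mu)$ for $g\geq5$.

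Let $a$ be diagonal with $\lfloor g/2\rfloor$ entries $2$, equally many entries $\frac12$, and one entry $1$ if $g$ is odd. Since $a\tp{a}\geq\frac14I$, we have $h(xa)\geq h(x)/4$. Lemma \ref{oh}, applied to $h-m$, gives
$$\tfrac14\|h\|^2\leq\int h(xa)h(x)\,d\mu\leq m^2+\Xi_\R(4)^{\lfloor g/2\rfloor}\|h\|^2.$$
Hence $\|h-m\|\leq\|h\|\leq3m$ for large $g$.

Let $n_\ell=(\ell^g-1)/(\ell-1)$. Define $t_+f(x)$ as the average of $f(\ell^{-1/g}Ax)$ over the $n_\ell$ sublattices $\Z^gA$ of index $\ell$ in the lattice $\Z^g$ of row vectors, with $\det A>0$. Define $t_-f(x)$ as the average of $f(\ell^{1/g}Ax)$ over the overlattices of index $\ell$. These operators are adjoint, and
$$t_+t_-=n_\ell^{-1}+(1-n_\ell^{-1})\,t_0,$$
where $t_0$ is the normalized Hecke operator of $\diag(\ell,1,\dots,1,\ell^{-1})$. As in \cite{COU}, we identify $L^2(\mu)$ with the $SL_g(\Z_\ell)$-fixed vectors in
$$L^2\big(SL_g(\Z[1/\ell])\backslash(SL_g(\R)\times SL_g(\Q_\ell))\big).$$
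By strong approximation, only the constants are invariant under $SL_g(\Q_\ell)$. So on functions of mean zero, Lemma \ref{oh} gives $\|t_0\|\leq3/\ell$, and hence $\|t_\pm\|\leq2\ell^{-1/2}$.

Now consider the symplectically self-dual lattices $L'\subset\Q^{2g}$ which meet $\Z^{2g}$ in a sublattice of index $\ell$. Each is $\Z^{2g}\gamma$ for a unique coset $\Gamma_g\gamma\subset Sp_g(\Q)$. We may take $\gamma=\left(\begin{smallmatrix}A&*\\0&\tp{A}^{-1}\end{smallmatrix}\right)$ with $\det A>0$. Then $\Z^gA$ is the projection of $L'$ to the first $g$ coordinates. Put
$$\tilde F=\prod_\gamma F|_k\gamma.$$
It has level one, because $\Gamma_g$ permutes the cosets. The coefficient of $F|_k\gamma$ at $\tp{A}TA$ is $a_F(T)$ times a power of $\ell$ and a root of unity. So $\tilde F$ is $\p$-integral and nonzero modulo $\p$, and (\ref{add}) gives $h_{\tilde F}(Y)=\sum_\gamma h_F(AY\tp{A})$.

It remains to count the $A$. For each line in $\mathbb F_\ell^{2g}$, take a generator $v=(v_1,v_2)\in\Z^{2g}$, with $v_1=0$ if $\ell\mid v_1$. Let $L_v$ consist of the integral vectors whose symplectic product with $v$ is divisible by $\ell$, and fix $u\in\Z^{2g}\setminus L_v$. The lattices $L'$ are
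$$L_v+\Z(v/\ell+ju),\qquad j\in\Z/\ell\Z.$$
If $v_1\neq0$, the projection is $\Z^g+\Z v_1/\ell$, and each overlattice arises $\ell^{g+1}$ times. If $v_1=0$, the projection is the sublattice defined by $v_2$ when $j=0$, and is $\Z^g$ otherwise. Therefore $\tilde k=n_\ell(\ell^{g+1}+\ell)k$, and
\begin{align*}
h_{\tilde F}&=n_\ell\big(\ell^{g+1-2/g}\,t_-h+(\ell-1)h+\ell^{2/g}\,t_+h\big),\\
m(\tilde F)&=n_\ell\big(\ell^{g+1-2/g}+\ell-1+\ell^{2/g}\big)m.
\end{align*}
The first assertion follows. Since $\ell-1\leq\ell^{-1/2}\ell^{g+1-2/g}$, the second follows from the bounds for $\|t_\pm\|$ and $\|h-m\|$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{mean}}]
We may assume $m(F)>0$. By Bertrand's postulate there is a prime $\ell\neq p$ with $g^{201}\leq\ell\leq4g^{201}$. Take $\tilde F$ from Lemma \ref{smooth}, and put $\tilde m=m(\tilde F)$. For $x\in SL_g(\R)$ and $Y\geq0$ set
$$\mathcal K_x=\Big\{\frac g{\tilde m}\tp{x}Tx:T\in\supp\tilde F\Big\},\qquad u_x(Y)=\frac1g\inf_{Q\in\mathcal K_x}\tr(QY).$$
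Thus $u_x(Y)=h_{\tilde F}(xY\tp{x})/\tilde m$. Write $|Q|$ for the Hilbert--Schmidt norm. Let $\mathcal B$ consist of an orthonormal basis of the traceless symmetric matrices together with its negatives.

For $0<\rho\leq1$, call $x$ \emph{$\rho$-round} if $|u_x(Y)-1|\leq\rho^2$ for $Y=I$ and for all $Y=e^{\rho B}$ with $B\in\mathcal B$. By Lemma \ref{smooth}, Chebyshev's inequality and the right invariance of $\mu$,
\begin{equation}\label{notround}
\mu(x\text{ is not $\rho$-round})\leq162N\ell^{-1}\rho^{-4}.
\end{equation}
If $x$ is $\rho$-round, then
\begin{equation}\label{cap}
Q\in\mathcal K_x,\quad\tr Q\leq g(1+\rho^2)\qquad\Longrightarrow\qquad|Q-I|\leq5g^2\rho.
\end{equation}
Indeed, $e^{\rho B}\leq(1+\rho^2)I+\rho B$, so
$$g(1-\rho^2)\leq\tr(Qe^{\rho B})\leq g(1+\rho^2)^2+\rho\tr(QB).$$
Since $\mathcal B=-\mathcal B$, we get $|\tr(QB)|\leq4g\rho$ for all $B\in\mathcal B$. Together with $|\tr Q-g|\leq g\rho^2$, this proves (\ref{cap}).

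Put $r=g^{-23}$. Call $x$ \emph{good} if the following hold:
\begin{enumerate}[(a)]
\item $x$ and all $xe^{rB/2}$ with $B\in\mathcal B$ are $g^{-49}$-round;
\item $x$ is $g^{-10}$-round;
\item $L_x$ has a basis with $|b_i|^2\leq g^3$ for all $i$.
\end{enumerate}
By (\ref{notround}), and Proposition \ref{basis} with $Q=I$, the good $x$ have measure at least $\frac12$ for large $g$. Fix a good $x$. We show that the ray through $(x\tp{x})^{-1}$ meets a narrow face of $\tilde F$.

For $B\in\mathcal B$, let $Q_B\in\mathcal K_x$ minimize $\tr(Qe^{rB})$. By (a), and (\ref{cap}) at $xe^{rB/2}$, we have $e^{rB/2}Q_Be^{rB/2}\leq(1+r^2)I$. Hence
$$Q_B\leq(1+r^2)e^{-rB}\leq(1+4r^2)I-rB.$$
The function $u_x$ is upper semicontinuous, so it attains its maximum on $\{Y\geq0:\tr Y=g\}$ at some $Y^*$. Comparing with $Y=I$, we find for all $B\in\mathcal B$
$$g(1-r^2)\leq g\,u_x(Y^*)\leq\tr(Q_BY^*)\leq g(1+4r^2)-r\tr(BY^*).$$
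It follows that
$$|Y^*-I|\leq5g^2r,\qquad1-r^2\leq u_x(Y^*)\leq1+4r^2.$$
In particular $Y^*>0$. Let $P$ be the face of $\tilde F$ defined by $xY^*\tp{x}$.

Any $Q\in\mathcal K_x$ minimizing $\tr(QY^*)$ satisfies
$$\tr Q\leq g\,\frac{1+4r^2}{1-5g^2r}\leq g(1+g^{-20}).$$
So $|Q-I|\leq5g^{-8}$, by (b) and (\ref{cap}). Write the basis in (c) as the columns of $x^{-1}U$ with $U\in GL_g(\Z)$. If $T$ corresponds to $Q$, the entries of $\tp{U}TU$ are $(\tilde m/g)\tp{b_i}Qb_j$. Hence $P$ is $w$-narrow for $w=\lfloor20g^{-6}\tilde m\rfloor$.

The convex hull of these minimizing $Q$ contains a scalar matrix $\tau I$. Otherwise some traceless symmetric matrix would have positive inner product with all of them, and moving $Y^*$ in that direction would increase $u_x$. Taking the inner product with $Y^*$ gives $\tau=u_x(Y^*)\geq1-r^2$. Thus $P$ contains $(\tau\tilde m/g)(x\tp{x})^{-1}$.

There are countably many faces, and the cone over a face of dimension less than $N-1$ has measure zero. So $P$ is a facet for almost every good $x$. Under $x\mapsto(x\tp{x})^{-1}$, the measure $\mu$ becomes the normalized cone measure on $\{T>0:\det T=1\}/GL_g(\Z)$. Proposition \ref{volume} now gives
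$$\tfrac12\,v_g\big((1-r^2)\tilde m/g\big)^N\leq V_g\big(\tilde k+80g^{-3}\tilde m\big)^N.$$
Take $N$-th roots. Since $g(V_g/v_g)^{1/N}=O(g^{3/2})$, the term involving $\tilde m$ on the right can be absorbed on the left, and we obtain
$$\tilde m/\tilde k\leq\big(1+O(g^{-1})\big)\,g\,(V_g/v_g)^{1/N}.$$
Finally $\ell^{2/g}=1+O(g^{-1}\log g)$, so Lemma \ref{smooth} and (\ref{stirling}) give the theorem.
\end{proof}

\subsection{The Sturm bounds}
We treat level one first.

\begin{prop}\label{level1}
Theorem \ref{main1} holds for the full modular group.
\end{prop}

\begin{proof}
Suppose that $F\not\equiv0\pmod\p$, and let $0<\eps\leq1$. By Markov's inequality, $h_F(x\tp{x})\leq(1+\eps)m(F)$ on a set of measure at least $\eps/2$. If $g$ is large in terms of $\eps$, this set contains an $x$ for which $L_x$ satisfies the conclusions of Proposition \ref{basis}. Take $T\in\supp F$ with $\tr(Tx\tp{x})=h_F(x\tp{x})$, and put $Q=\tp{x}Tx$. By Theorem \ref{mean},
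$$\tr Q\leq(1+\eps)^2e^{-3/4}(g/2\pi)^{3/2}k.$$
A basis of $L_x$ consists of the columns $b_i$ of $x^{-1}U$ for some $U\in GL_g(\Z)$. The matrix $\tp{U}TU$ lies in $\supp F$ and has diagonal entries $Q[b_i]$. The first basis of Proposition \ref{basis} thus gives an element of $\supp F$ with trace at most $(1+2\eps)(1+\eps)^2\kappa g^{5/2}k$. The second gives one with all diagonal entries at most $C_1g^{3/2}k$. Since $\eps$ is arbitrary, both assertions follow, with $C_0=C_1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main1}}]
We use the norm argument of \cite{St} and \cite{CCK}. Suppose that $F\not\equiv0\pmod\p$. Let $\gamma_1=1,\gamma_2,\dots,\gamma_i$ represent $\Gamma\backslash\Gamma_g$. By Shimura \cite{Sh}, the coefficients of each $F|_k\gamma_j$ lie in a number field and have bounded denominators. After enlarging the field, we can choose constants $c_j$ such that $c_jF|_k\gamma_j$ is $\p$-integral and nonzero modulo $\p$. By (\ref{add}),
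$$G=F\prod_{j=2}^ic_jF|_k\gamma_j\in M_{ki}(\Gamma_g)$$
is nonzero modulo $\p$. By Proposition \ref{level1}, each of the two ranges contains some $T\in\supp G$. We can write $T=T_1+T_2$ with $T_1\in\supp F$ and $T_2\geq0$. Then $T_1$ lies in the same range, so neither (1) nor (2) holds.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main2}}]
The forms with coefficients in $\Z$ make up a lattice $M_\Z$ with $M_\Z\otimes\C=M_k(\Gamma_g)$; see \cite[Ch.~V]{FC}. By Theorem \ref{main1}, the map
$$M_\Z\to\Z^\Sigma,\qquad F\mapsto(a_F(T))_{T\in\Sigma},$$
is injective modulo every prime. It is therefore injective with all elementary divisors equal to $1$, and it has a left inverse over $\Z$. Composing this inverse with $F\mapsto a_F(T')$ gives the required linear combination.
\end{proof}

\section{\bf Examples}\label{examples}

We show that the bounds are sharp by a dimension count of the kind used by Tai \cite{Ta}. A single form serves for all primes.

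\begin{prop}\label{sharp}
Let $0<\eps<1$, and let $g$ be large in terms of $\eps$. For every sufficiently large even $k$, there is a form $F\in M_k(\Gamma_g)$ whose coefficients are integers with greatest common divisor $1$, such that
$$a_F(T)=0\quad\text{whenever}\quad\tr T\leq(1-\eps)\kappa g^{5/2}k.$$
\end{prop}

\begin{proof}
Let $\theta_g$ be the volume of $\{T\geq0:\tr T\leq1\}$. The gamma integral of the cone of positive matrices gives
$$N!\,\theta_g=\int_{T>0}e^{-\tr T}\,dT=(4\pi)^{g(g-1)/4}\prod_{j=2}^{g+1}\Gamma(j/2).$$
By Stirling's formula, $\theta_g^{1/N}\sim2e^{1/4}(2\pi)^{1/2}g^{-3/2}$. Together with (\ref{stirling}), this gives
$$(V_g/\theta_g)^{1/N}\sim\kappa g^{5/2}.$$
Put $t=(1-\eps)\kappa g^{5/2}$, so that $\theta_gt^N<V_g$ for large $g$. As $k\to\infty$, the number of $T\in\Lambda$ with $T\geq0$ and $\tr T\leq tk$ is asymptotic to $\theta_gt^Nk^N$. For large even $k$, this number is smaller than the rank of $M_\Z$. Hence all these coefficients vanish for some nonzero $F\in M_\Z$. Divide $F$ by the greatest common divisor of its coefficients.
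\end{proof}

This form is nonzero modulo every prime. So $\kappa$ cannot be decreased in Theorem \ref{main1}\,(1), even for a single fixed $p$. By the proof of Proposition \ref{level1}, the leading constant in Theorem \ref{mean} cannot be decreased either. The same form has $a_F(T)=0$ whenever all $t_{ii}\leq(1-\eps)\kappa g^{3/2}k$. So for every prime, the best diagonal bound in level one that is proportional to $k$ lies between $(\kappa-o(1))g^{3/2}k$ and $C_0g^{3/2}k$.

\end{document}
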